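\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\smallskip\noindent{\it Proof.} }
\newcommand{\done}{\hfill$\Box$\medskip}
\begin{document}
\title{Fractional Quantum Hall Effect, Neutral Fermions and the Entanglement of Even Denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove a microscopic form of the odd denominator rule. If a gapped ground state of interacting lattice electrons has Hall conductance $p/q$ and topological entanglement entropy $\gamma$, then $e^{2\gamma}\ge q$, and $e^{2\gamma}\ge 4q$ when $q$ is even. These are the values expected for the Laughlin and Moore--Read states. No anyon theory, trial wave function or translation symmetry is assumed. The result follows from inequalities for finite regions which hold whether or not $\gamma$ exists. The factor four comes from a neutral fermion whose existence is forced by the Fermi statistics of the electrons.
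\end{abstract}
PACS numbers: 73.43.Cd, 03.65.Ud, 05.30.Pr\\[0.4cm]

\noindent
In the fractional quantum Hall effect (FQHE) the Hall conductance, in units of $e^2/h$, has plateaus at fractions $\sigma=p/q$. Throughout, $p$ and $q\ge1$ are coprime. In a clean sample $\sigma$ is the filling factor. Most observed denominators are odd, as are those of Laughlin's states \cite{Lau} and of Jain's composite fermions \cite{Jain}. Asselmeyer and He\ss\ \cite{AH} proposed a topological reason. In their toy model the electrons puncture the configuration space, and adding the fluxes of the resulting spin structures (``exotic spinors'') gives an odd denominator. However, there is a plateau at $5/2$ \cite{Wil}, and paired states allow even $q$ \cite{MR}. A general theorem therefore cannot forbid even denominators. It can only say what they cost.

Within the algebraic theory of anyons this cost is known. Odd denominators are tied to minimal degeneracy \cite{Sei}, and Cheng et al.\ \cite{Che} showed that the total quantum dimension obeys ${\cal D}^2\ge q$ for odd $q$ and ${\cal D}^2\ge4q$ for even $q$. The ground state should display $\cal D$ through its topological entanglement entropy $\gamma$ \cite{TEE}. The inequality $\gamma\ge\log{\cal D}$ was derived in \cite{Kim,Lev,KKR}, but from exact structural assumptions on the state, such as strictly local string operators and perfectly distinguishable anyon sectors.

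The theorems which start from a Hamiltonian do not, to our knowledge, distinguish even from odd $q$. They show that $q$ divides the torus degeneracy \cite{BBDF}, or that $q$ is at most the number of anyon sectors when that number is finite \cite{BCFO,Dro}. A parity constraint has been proved for invertible states, where $\sigma$ is an integer and is even for bosons \cite{KS}. A fractional version for bosons, in terms of the number of sectors, is conjectured in \cite{Dro}.

The aim of this Letter is to derive the entropic cost of an even denominator from locality, charge conservation and a spectral gap. Inserting $q$ flux quanta creates an excitation of integer charge $p$. For even $q$ this charge is odd while the excitation is a boson, so it cannot consist of electrons. We show that it can then be detected from a distance, and that this raises an entropy bound twice, by $\log2$ each time.

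We consider a square lattice with a bounded number of fermion modes per site. Let $Q_R$ be the number of electrons in a region $R$. The Hamiltonian is $H=\sum_zh_z$, where $h_z$ is self-adjoint, has norm at most one, conserves charge and is supported within $r$ lattice spacings of $z$. This allows magnetic fields, spin couplings, disorder and any interaction of finite range. A state $\omega$ is a {\it gapped ground state} if, for some $\Delta>0$ and all local $a$,
\[
\omega(a^\dagger[H,a])\ge\Delta\big(\omega(a^\dagger a)-|\omega(a)|^2\big).
\]
Then $\omega$ is pure. In its Hilbert space $\cal H$ it is a vector $\Omega$ with $H\Omega=0$ and $H\ge\Delta$ on $\Omega^\perp$. This is compatible with topological degeneracy on a torus.

Let $\tau_t$ be the time evolution. Choose a real even function $f$ of integral one, with Fourier transform supported in $(-\Delta,\Delta)$ and $f(t)=O(e^{-|t|^a})$ for every $a<1$ \cite{BMNS}. The filtered operator $\bar O=\int f(t)\tau_t(O)\,dt$ satisfies $\bar O\Omega=\omega(O)\Omega$. If $w$ is the decaying solution of $w'=f-\delta$, integration by parts gives
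\begin{equation}
\bar Q_Z=Q_Z-K(Z),\quad K(Z)=\sum_z\kappa_z(Z),\quad
\kappa_z(Z)=\int w(t)\,\tau_t\big(i[h_z,Q_Z]\big)\,dt .
\end{equation}
The term $\kappa_z(Z)$ is additive in $Z$ and vanishes unless $z$ is within $r$ spacings of the boundary $\partial Z$. For infinite $Z$ these sums are understood inside commutators. Since $\Omega$ is an eigenvector of each one-site $\bar Q_y$,
\begin{equation}\label{inv}
\omega([\bar Q_Z,O])=0
\end{equation}
for every $Z$. Taking the whole plane shows that $\omega$ is gauge invariant, hence even. Up to a sign convention, the Hall conductance is given by the Kubo formula \cite{BBDF,KS,Dro}
\begin{equation}\label{kubo}
\sigma=2\pi\,\omega\big(i[K(Z_x),K(Z_y)]\big),\qquad Z_x=\{x>0\},\quad Z_y=\{y>0\}.
\end{equation}

From now on we measure lengths in the maximum norm, in units of $L$ lattice spacings, with $L$ large. The origin is the centre of an arbitrary plaquette. A quantity is {\it negligible} if it is $O(e^{-L^a})$ for every $a<1$, uniformly in the choice of origin. We write $\approx$ for equality up to a negligible error in norm. Let $S$ be the von Neumann entropy of $\omega$ and $N[k]$ the $k$-neighbourhood of a rectangle $N$. We use the annulus
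\[
A=[-20,20]\times[-40,-20],\quad C=[-20,20]\times[20,40],\quad B=\{20\le|x|\le40,\ |y|\le40\}
\]
and two rectangles, which cover its hole and its left side:
\[
P=[-23,23]^2,\qquad P'=[-41,-17]\times[-41,41].
\]
The numbers matter only in that they leave enough room. Define
\begin{align*}
I(A:C|B)&=S(AB)+S(BC)-S(B)-S(ABC),\\
\mu(N)&=S(N[2])+S(N[3])-S(N[3]\setminus N[2]),\\
\Gamma&=I(A:C|B)+\mu(P)+\mu(P').
\end{align*}
All three are nonnegative. The quantity $\mu(N)$ is the mutual information between $N[2]$ and the exterior of $N[3]$. By {\it the three copies} we mean this figure and its horizontal translates by $\pm d$, for any lattice distance $100\le d\le200$.

\head{Theorem.} {\it Let $\omega$ be a gapped ground state and $0<\beta<1$. There is a negligible $\epsilon_L$ such that the following hold for large $L$.

(a) If $\sigma=p/q$, then $I(A:C|B)\ge\log q-\epsilon_L$. If $\sigma$ is irrational, then $I(A:C|B)\to\infty$ as $L\to\infty$.

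(b) If $q$ is even and $\mu(P),\mu(P')\le L^\beta$ in all three copies, then at least one copy has
\[
I(A:C|B)\ge\log 4q-\epsilon_L .
\]

(c) If $q$ is even then, with no assumption on $\mu$, at least one copy has
\[
\Gamma\ge\log4q-\epsilon_L .
\]}

If $\omega$ is horizontally periodic up to an on-site gauge transformation, we may take $d$ to be a period, and the bounds hold for every copy. The entropy $\gamma$ is defined when the entropy of a large region is a sum of local boundary terms, minus $\gamma$ per boundary component, plus $o(1)$ \cite{TEE}. The boundary terms cancel in $I$ and in $\mu$, leaving $I\to2\gamma$ and $\mu\to0$. Hence, whenever $\gamma$ is defined,
\begin{equation}\label{rule}
e^{2\gamma}\ge q\quad(q\mbox{ odd}),\qquad e^{2\gamma}\ge4q\quad(q\mbox{ even}).
\end{equation}

The proof uses standard consequences of the Lieb--Robinson bound \cite{NSY}. Put $k_z=\bar h_z-\omega(h_z)$, so that $k_z\Omega=0$ and $\sum_zk_z$ generates $\tau_t$. For each $a<1$, the operators $\kappa_z(Z)$ and $k_z$ are within $O(e^{-s^a})$ of charge conserving operators supported within $s$ spacings of $z$. So is $\tau_t(k_z)$, when $|t|$ is at most a small multiple of $s$.

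Call an operator {\it localized} at a set if, for every fixed $\varepsilon>0$, it is $\approx$ an operator supported in the $\varepsilon$-neighbourhood of that set. An evolution for a bounded time, generated by on-site terms and terms with the above tails, preserves localization. Up to a negligible error, its action depends only on the terms within distance $\varepsilon$. The errors keep decaying at larger distances, so they can be summed over sites, and they are unaffected by ancillas.

We also use exponential clustering \cite{HK,NSY}. For even fermionic states strong subadditivity holds \cite{AM}, complementary parts of a pure state have equal entropy, and so the Araki--Lieb inequality holds. By Fannes' inequality, a negligible change of a state on $O(L^2)$ sites changes its entropy negligibly.

We first construct flux strings, following \cite{BBDF,KS}. Let $m$ be a path in the boundary of a finite polygon $Z$ with axis-parallel edges, oriented with $Z$ on its left. We require that $\partial Z$ continue straight for one unit beyond the ends of $m$, and otherwise stay at distance at least one from $m$. Set
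\begin{equation}
\hat Q_m=Q_Z-\sum_{z\ {\rm within}\ r\ {\rm spacings\ of}\ m}\kappa_z(Z),\qquad W_m=e^{2\pi i\hat Q_m}.
\end{equation}
The unitary $e^{i\theta F}e^{-i\theta F'}$ is the evolution generated by $e^{i\theta F}(F-F')e^{-i\theta F}$. Take $F=\hat Q_m$ and $F'=Q_Z$ or $\bar Q_Z$, and use $e^{2\pi iQ_Z}=1$. For each fixed integer $n$ this gives two facts.

\smallskip\noindent
(S1) $W_m^n$ is localized at $m$. Its action on a region depends only on the oriented path near that region, and reversing the path inverts it. Likewise $e^{2\pi in\bar Q_Z}$ is localized at $\partial Z$.

\smallskip\noindent
(S2) $W_m^ne^{-2\pi in\bar Q_Z}$ is localized at $\partial Z\setminus m$.

\smallskip\noindent
So $W_m^n\Omega$ agrees with $\Omega$ on any region that keeps away from $m$, and also on any region that keeps away from $\partial Z\setminus m$. In particular it agrees with $\Omega$ near every point except the ends of $m$.

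Two strings inside $A$ are needed. The operator $W_P$ belongs to the path $\ell$ from $(0,-21)$ to $(0,-39)$, on the boundary of $[0,50]\times[-50,50]$. The operator $W_{P'}$ belongs to the path $\ell'$ from $(-19,-30)$ to $(19,-30)$, on the boundary of $Y=[-30,30]^2$. For $N=P$ or $P'$, the string $W_N$ starts in $N$ and crosses the frame $N[6]\setminus N$ once. We call $N$ a {\it detector}.

Choose one detector in each copy: $N_1$ in the middle, $N_2$ on the left and $N_3$ on the right. We join them by three legs. Leg $i$ starts where the string of $N_i$ starts and follows it to the vertical axis of its copy. It then runs down that axis to $y=-60$, and horizontally to the junction $(0,-60)$. Prolong each leg past its starting point by one unit, and then vertically up to $y=60$. For $j=2,3$ let $Z_j$ be the region between the prolonged legs $1$ and $j$, and let $m_j\subset\partial Z_j$ be the union of these two legs before prolongation. Put
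\[
T_2=W_{m_2}^{\,q},\qquad T_3=W_{m_3}^{-q}.
\]
By (S1), $T_2$ and $T_3$ act in the same way on $N_1[6]$. For $i=1,j$, the operator $T_j$ acts on $N_i[6]$ as $W_{N_i}^{\pm q}$.

The first lemma gives the charge and statistics of inserted flux. It is essentially known \cite{KS}, and we derive the form that we need.

\head{Lemma 1.} {\it (i) Suppose the boundary of a rectangle $Z'$ crosses $m$ once, at a right angle and at distance at least one from all ends and corners, and otherwise keeps away from $m$. Then for fixed $n$
\[
\bar Q_{Z'}W_m^n\Omega\approx\big(\omega(Q_{Z'})\pm n\sigma\big)W_m^n\Omega ,
\]
with a sign independent of $n$.

(ii) If $\sigma=p/q$, then $T_2T_3\Omega\approx(-1)^{pq}\,T_3T_2\Omega$.}

\pf For finite $Z,Z'$, expanding the commutator gives $i[\bar Q_Z,\bar Q_{Z'}]=\sum_zj_z$ with
\begin{equation}\label{jz}
j_z=\frac i2\Big([Q_{Z'}+\bar Q_{Z'},\kappa_z(Z)]-[Q_Z+\bar Q_Z,\kappa_z(Z')]\Big).
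\end{equation}
This is additive and antisymmetric in $Z,Z'$, and it vanishes if either set is the whole plane. Hence $j_z$ is negligible except near points where at least three of the four regions cut out by $Z$ and $Z'$ meet. Let $J$ be the part of the sum near one such point, and $J_{\rm far}$ the rest. Since $(J+J_{\rm far})\Omega=0$, the variance of $J$ is minus its covariance with $J_{\rm far}$. Clustering gives $J\Omega\approx c\,\Omega$ with $c=\omega(J)$.

To find $c$, extend $Z,Z'$ from that point to half-planes or quadrants. By (\ref{inv}), $c$ is approximately
\[
c(Z,Z')=\frac i2\sum_z\omega\big([Q_{Z'},\kappa_z(Z)]-[Q_Z,\kappa_z(Z')]\big).
\]
Equations (\ref{inv}) and (\ref{kubo}) give $c(Z_x,Z_y)=-\sigma/2\pi$. If $Z$ is finite, both sums vanish by (\ref{inv}). Exhausting $Z$ by finite sets shows that $c$ also vanishes for a strip transverse to a half-plane, and for opposite quadrants. The first fact makes $c$ independent of position. The second, applied to the quadrants I--IV, gives $c({\rm I},{\rm II})=c({\rm IV},{\rm I})$ and then $c(Z_x,Z_y)=2c({\rm I},{\rm II})$. Thus $c\approx\pm\sigma/2\pi$ at a crossing and $c\approx\pm\sigma/4\pi$ at a T-junction.

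Near the crossing in (i), or the junction in (ii), the operators $\hat Q$ coincide with the operators $\bar Q$, whose exponentials preserve $\Omega$ up to a phase. Therefore $J\Phi\approx c\Phi$ for every $\Phi$ obtained from $\Omega$ by boundedly many exponentials of the $\hat Q$ with bounded angles.

For (i) we write
\[
W_m^{-n}\bar Q_{Z'}W_m^n-\bar Q_{Z'}=-\int_0^{2\pi n}e^{-iu\hat Q_m}\,i[\hat Q_m,\bar Q_{Z'}]\,e^{iu\hat Q_m}\,du .
\]
The commutator is $\approx J-i[Q_Z,K_{\rm far}]$, where $K_{\rm far}$ is the part of $K(Z')$ away from $m$. On the second term $\hat Q_m$ acts as $Q_Z$, so this term integrates to zero over full periods. Applied to $\Omega$, the first term gives $-2\pi nc\approx\pm n\sigma$.

For (ii) let $F=\hat Q_{m_2}$ and $F'=\hat Q_{m_3}$. Formula (\ref{jz}) holds for $F,F'$, with each $\kappa_z$ dropped outside its path. Along leg 1, including its end, $F+F'$ is locally the total charge. Along the other legs only one of $F,F'$ is present. So $i[F,F']\approx J$ at the junction. Integrating this relation on the vectors $\Phi$, first in $\theta$ and then in $\theta'$, gives
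\[
e^{i\theta F}e^{i\theta'F'}\Omega\approx e^{i\theta\theta'c}\,e^{i\theta'F'}e^{i\theta F}\Omega .
\]
For $\theta=-\theta'=2\pi q$ the phase is $e^{\pm i\pi q^2\sigma}=(-1)^{pq}$. \done

Next we show that the gap leaves only two possibilities for states which look alike locally: they are almost equal or almost orthogonal. The fidelity of two density matrices is ${\sf F}=\|\sqrt{\rho_1}\sqrt{\rho_2}\|_1$.

\head{Lemma 2.} {\it Let $N$ be a detector.

(i) If $\mu(N)\le L^\beta$, then $S(N[1])+S(N[4])-S(N[4]\setminus N[1])$ is negligible.

(ii) Let $\omega'$ be the state of $T\Omega$, where $T=W_N^{\pm q}$. The fidelity of $\omega$ and $\omega'$ on $N[6]\setminus N$, multiplied by their norm distance on $N[5]\setminus N[1]$, is negligible.}

\pf In (i) let $R$ be the complement of the frame $N[3]\setminus N[2]$. In (ii) let $R=N[6]\setminus N$. Let $R^-$ be $R$ with a layer of width one removed along its boundary. Call $z$ {\it near} if it is within $1/2$ of $R^-$. Let $O$ be even and localized at $R^-$, with $\|O\|\le1$, and let $\|\Phi\|\le1$. We claim that
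\begin{equation}\label{rigid}
\sum_{z\ {\rm near}}\|k_z\Phi\|\approx0\quad\Longrightarrow\quad
\langle\Omega,O\Phi\rangle\approx\omega(O)\langle\Omega,\Phi\rangle ,
\end{equation}
uniformly in the support of $O$. Indeed, $u(t)=\langle\Omega,\tau_t(O)\Phi\rangle$ has derivative $i\sum_z\langle\Omega,[k_z,\tau_t(O)]\Phi\rangle$. Since $k_z\Omega=0$, a near term is at most $\|k_z\Phi\|$. The other terms have a negligible sum by locality, as long as $|t|$ is below a small multiple of $L$. Larger times have negligible weight in $f$. So $u(0)\approx\int fu\,dt=\langle\Omega,\bar O\Phi\rangle$, which is the claim.

Now let $\omega_1=\omega$ and $\omega_2$ be even states on $R$ with density matrices $\rho_1,\rho_2$. Choose a contraction $U$ such that the functional $\varphi(O)={\rm tr}(\sqrt{\rho_1}\,O\sqrt{\rho_2}\,U)$ has $\varphi(1)={\sf F}$. For even $a,b$ in $R$,
\[
|\varphi(a^\dagger b)|^2\le\omega_1(a^\dagger a)\,\omega_2(b^\dagger b).
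\]
By the Riesz lemma, $\varphi(O)=\langle\Omega,O\Phi\rangle$ for some $\Phi$ in the closure of the vectors $a\Omega$, and the inequality gives $\|b\Phi\|^2\le\omega_2(b^\dagger b)$. Suppose $\omega_2$ agrees with $\omega$ around all near sites, with summable errors. Approximating $k_z$ inside $R$ then verifies the hypothesis of (\ref{rigid}), so $\varphi(O)\approx{\sf F}\omega_1(O)$. If the same argument applies with the states exchanged, we obtain
\begin{equation}\label{dich}
{\sf F}\,|\omega_1(O)-\omega_2(O)|\approx0\qquad\mbox{for $O$ in $R^-$, }\ \|O\|\le1 .
\end{equation}

For (ii) take $\omega_2=\omega'$, which agrees locally with $\omega$ by (S1) and (S2). Exchanging the states gives a vector $\Phi'$ with $\langle T\Omega,O\Phi'\rangle=\overline{\varphi(O^\dagger)}$ and $\|b\Phi'\|^2\le\omega(b^\dagger b)$. Apply (\ref{rigid}) to $T^\dagger\Phi'$ and $T^\dagger OT$. Its hypothesis holds because $Tk_zT^\dagger$ is localized at $z$, so that $\|k_zT^\dagger\Phi'\|$ is at most $\|k_zT^\dagger\Omega\|$ plus a negligible error. This proves (\ref{dich}), which is (ii).

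For (i), use a Jordan--Wigner ordering with the frame first, $N[2]$ second and the exterior last. As $\omega$ is pure, $\cal H$ factorizes accordingly. The even operators in $R$ are weakly dense among the even operators on the last two factors. All reduced density matrices have rank $e^{O(L^2)}$, and the Schmidt decomposition identifies $\mu(N)$ with the mutual information of these two factors. Let $\omega_2$ be the product of the two marginals. The relative entropy bound $-2\log{\sf F}\le\mu(N)$ gives ${\sf F}\ge e^{-L^\beta/2}$.

The states $\omega_1,\omega_2$ agree on each of the two parts of $R$. Moreover $\omega_2$ is itself the restriction of a gapped ground state: take two uncoupled layers, with $N[2]$ in the first and the exterior in the second. The proof of (\ref{rigid}) applies there, with different layers regarded as infinitely far apart. So (\ref{dich}) holds. Dividing by $\sf F$ keeps the error negligible, since $\beta<1$. Thus $\omega$ is $\approx$ a product between $N[1]$ and the exterior of $N[4]$. By Kaplansky's density theorem and Fannes' inequality, their mutual information is negligible. It is the quantity in (i). \done

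By (ii) there is a negligible $\delta_L$ such that every detector is of one of two kinds. Either it {\it responds}, meaning that the fidelity is at most $\delta_L$ for at least one sign, or it is {\it blind}, meaning that the distance is at most $\delta_L$ for both signs. Fermi statistics enters in the next step.

\head{Lemma 3.} {\it Let $q$ be even and $\mu(N_i)\le L^\beta$ for $i=1,2,3$. For large $L$, the detectors $N_1,N_2,N_3$ are not all blind.}

\pf Suppose they are. We first erase the ends of the strings. For $N=N_i$, Lemma 2(i) and the Araki--Lieb inequality give
\[
I\big(N[1]:N[5]\setminus N[4]\ \big|\ N[4]\setminus N[1]\big)\approx0 .
\]
The Fawzi--Renner theorem \cite{FR} states that any $\rho_{123}$ can be recovered from $\rho_{23}$ by a channel from $2$ to $12$, with fidelity at least $e^{-I(1:3|2)/2}$. Apply it with the Jordan--Wigner ordering running outwards. We get a channel on $N[4]$ which discards $N[1]$ and then rebuilds it. It maps any even state that is $\approx\omega$ on $N[5]\setminus N[1]$ to a state that is $\approx\omega$ on $N[5]$. Averaging the channel with its parity conjugate, we may assume that each Kraus operator $a_\alpha$ is even or odd. Let $v_i=\sum_\alpha a_\alpha\otimes|\alpha\rangle$ be its isometry, with a bosonic ancilla $E_i$.

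Consider $\Phi=v_1v_jT_j\Omega$ for $j=2,3$. By blindness, $\Phi$ agrees with $\omega$ on $N_1[5]$ and on $N_j[5]$. Outside $N_1[4]\cup N_j[4]$ it agrees with $T_j\Omega$, and hence locally with $\omega$. Its energy $\sum_z(\langle\Phi,h_z\Phi\rangle-\omega(h_z))$ is therefore negligible. The gap gives
\begin{equation}\label{erase}
v_1v_jT_j\Omega\approx\Omega\otimes\xi_j
\end{equation}
for a unit vector $\xi_j\in E_1\otimes E_j$.

Only odd Kraus operators contribute to (\ref{erase}). To see this, let $i=1$ or $j$, and let $\Pi=\exp(i\pi\bar Q_{N_i[9/2]})$, so that $\Pi\Omega=\eta\Omega$ for a phase $\eta$. Since $p$ is odd, Lemma 1(i) gives $\Pi T_j\Omega\approx-\eta T_j\Omega$. But $v_iT_j\Omega$ agrees with $\omega$ on $N_i[5]$, so $\Pi v_iT_j\Omega\approx\eta\,v_iT_j\Omega$. Conjugation by $\Pi$ acts on $N_i[4]$ as fermion parity. The component of $v_iT_j\Omega$ with even labels $\alpha$ thus has both eigenvalues $\eta$ and $-\eta$, and is negligible. We may replace each $v_i$ in (\ref{erase}) by its odd part $g_i$. Odd parts belonging to different copies anticommute.

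Let $g_1'$ be $g_1$ with a fresh ancilla $E_1'$. Put $G_2=g_1g_2T_2$ and $G_3=g_1'g_3T_3$. Using (\ref{erase}) twice,
\begin{equation}\label{comm}
G_3G_2\Omega\approx\Omega\otimes\xi_2\otimes\xi_3\approx G_2G_3\Omega .
\end{equation}
On the other hand, up to negligible errors $T_2$ commutes with $g_3$, $T_3$ commutes with $g_2$, and $T_2g_1T_2^\dagger\approx T_3g_1T_3^\dagger=:\tilde g_1$. Reordering the odd factors gives
\[
G_3G_2\approx-\,g_3g_2\;g_1'\tilde g_1\;T_3T_2,\qquad
G_2G_3\approx g_3g_2\;g_1\tilde g_1'\;T_2T_3 .
\]
The operators $g_1'\tilde g_1$ and $g_1\tilde g_1'$ differ only by the swap $\Sigma$ of $E_1$ and $E_1'$. By Lemma 1(ii),
\begin{equation}\label{sign}
G_3G_2\Omega\approx-(-1)^{pq}\,\Sigma\,G_2G_3\Omega=-\Sigma\,G_2G_3\Omega .
\end{equation}
With (\ref{comm}), this says that $\Sigma$ has expectation $\approx-1$ in $\xi_2\otimes\xi_3$. That expectation is ${\rm tr}(\rho\rho')\ge0$, where $\rho,\rho'$ are the marginals on $E_1,E_1'$. This is a contradiction. \done

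It remains to turn detection into entropy. We use Levin's device of thinning $A$ \cite{Lev}. Suppose an even unitary in $A$, chosen by a uniformly random label $s$, is applied to a state $\rho$. Let $\lambda$ be the averaged state and $A'\subset A$. The label is independent of $BC$, so $I(A:C|B)_\rho=I(sA:C|B)\ge I(sA':C|B)$. The chain rule then gives
\begin{equation}\label{thin}
I(A:C|B)_\rho\ge I(A':C|B)_\lambda+I(s:A'BC)-I(s:A'B).
\end{equation}
We apply this twice, the second time to the complementary annulus of a purification.

\head{Proof of the Theorem.} Take $A'=[-20,20]\times[-38,-22]$. At negligible cost we replace $W=W_P$ by an even unitary supported in $A$, and $W_{P'}$ by one supported in $A'$. Apply (\ref{thin}) to the unitaries $W^s$, $0\le s<n$. By (S2) the states $W^s\Omega$ agree on $A'B$, so $I(s:A'B)\approx0$.

The loop $e^{2\pi i\bar Q_Y}$ is localized at $\partial Y$, which lies inside $A'BC$. By Lemma 1(i), $W^s\Omega$ is an approximate eigenvector of this loop, with eigenvalue a fixed phase times $e^{\pm2\pi is\sigma}$. Labels $s,s'$ with $(s-s')\sigma\notin\mathbb Z$ can therefore be distinguished on $A'BC$ with negligible error. If all pairs can be distinguished, Fano's inequality gives $I(s:A'BC)\approx\log n$. Taking $n=q$, or any fixed $n$ when $\sigma$ is irrational, proves (a).

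Now assume the hypotheses of (b). By Lemma 3 some copy contains no blind detector. We work in that copy, where both $P$ and $P'$ respond, and take $n=2q$. For one sign there is a projection $M$ in $P[6]\setminus P$ which distinguishes $\Omega$ from $W^{\pm q}\Omega$. Then $W^sMW^{-s}$ distinguishes $W^s\Omega$ from $W^{s\pm q}\Omega$, and it is localized at the same frame, inside $A'BC$. All $2q$ labels are now distinguishable, so
\begin{equation}\label{first}
I(A:C|B)_\omega\ge I(A':C|B)_\lambda+\log2q-\epsilon_L .
\end{equation}

Purify $\lambda$ by
\[
\Psi=(2q)^{-1/2}\sum_{s=0}^{2q-1}W^s\Omega\otimes|s\rangle .
\]
Here $\Omega$ may be replaced by a finite purification, of definite parity, of $\omega$ on a large square. Let $D$ be the complement of $A'BC$, including the register. Purity gives $I(A':C|B)_\Psi=I(A':C|D)_\Psi$. Let $V=W_{P'}^{\pm q}$, with a sign to which $P'$ responds, and let $A''=[-18,18]\times[-38,-22]$. Inequality (\ref{thin}) for the unitaries $V^t$, $t\in\{0,1\}$, yields
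\begin{equation}\label{second}
I(A':C|D)_\Psi\ge I(t:A''CD)-I(t:A''D).
\end{equation}

The last term is negligible. Indeed, $q\sigma$ is an integer, so the loop ${\cal L}=e^{\pm2\pi iq\bar Q_Y}$ has the same approximate eigenvalue on every $W^s\Omega$. It therefore fixes $\Psi$ up to a phase. By (S2), $V{\cal L}^\dagger$ is localized at $\partial Y\setminus\ell'$, which is at distance one from $A''D$. So $V\Psi$ and $\Psi$ agree on $A''D$.

The frame $P'[6]\setminus P'$ lies in $A''CD$ and is far from $\ell$. On it, $V^t\Psi$ agrees with $V^t\Omega$. Since $P'$ responds, $I(t:A''CD)\approx\log2$. Combining (\ref{first}) and (\ref{second}) proves (b).

Finally, if $\Gamma<\log4q$ in all three copies, then every $\mu$ is below $\log4q\le L^\beta$. Part (b) and $\Gamma\ge I(A:C|B)$ then give (c). \done

To summarize, the odd denominator rule holds for all gapped lattice electrons with sufficiently little topological entanglement. By (\ref{rule}), $e^{2\gamma}<4q$ forces $q$ to be odd. For example, $\gamma<\frac12\log8$ leaves only $q=1,3,5,7$.

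The two extra factors can be interpreted in the language of \cite{AH}. After $p$ electrons are removed, the excitation made by $q$ flux quanta is a neutral fermion. One factor of two records whether this fermion is present in the hole. The other records the definite value of its loop around the annulus, that is, a choice between the two spin structures counted by $H^1(S^1\times\mathbb R,\mathbb Z_2)$. In this reading, exotic spinors are what an even denominator requires.

The proof also applies to spin systems with integer on-site charges. There the $v_i$ commute and the parity step is omitted, so the factor in (\ref{sign}) is $(-1)^{pq}$. Parts (b) and (c) then hold whenever $pq$ is odd. This is an entropic analogue of the conjecture in \cite{Dro}, though it does not prove that conjecture.

The constants $q$ and $4q$ equal ${\cal D}^2$ for the minimal topological orders of \cite{Che}, which include the Laughlin, Jain and Moore--Read phases. They cannot be improved if those phases have gapped lattice realizations with the expected entropies, which we do not prove. Some choice among copies is to be expected without periodicity, since a non-Abelian quasiparticle pinned in the hole should lower $I(A:C|B)$ \cite{Lev}. Unscreened Coulomb forces and continuum models are not covered.

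\section*{Acknowledgments}
Several ideas are borrowed. The filtered terms $k_z$ are Kitaev's \cite{Kit}, and testing statistics at a T-junction is due to Levin and Wen \cite{LW}. Comparing the statistics of flux with that of local operators goes back to Senthil and Levin \cite{SL}, and was made rigorous for invertible states in \cite{KS}. Refilling a hole by a recovery channel is in the spirit of the entanglement bootstrap \cite{SKK}. For unique gapped ground states of finite spin systems, \cite{OAI} proves a sublinear bound on mutual information and amplifies it, by a different method, to a rapidly decaying one. Lemma 2(i) is a counterpart of that amplification. No result of \cite{OAI} is used here.

\end{document}
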